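\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\C{\mathcal{C}}
\def\e{\varepsilon}
\def\d{\delta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{thmA}{Theorem \ref{nitsche}}
\newtheorem*{thmB}{Theorem \ref{ends}}
\newtheorem*{corC}{Corollary \ref{oneplane}}

\begin{document}
\title{The Nitsche conjecture for anisotropic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we show that Nitsche's conjecture, proved by Collin for the area functional, holds for every smooth parametric elliptic integrand on $\R^3$. Namely, up to homotheties and translations, exactly one embedded stationary surface meets each horizontal plane in a Jordan curve. We also show that a properly embedded stationary annular end that lies in a half-space has finite total curvature. The integrand need not be even, symmetric or close to the area, and no bound on the area or on the curvature of the surface is assumed.
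\end{abstract}

\section{Introduction}

Nitsche~\cite{ni} proved that a complete minimal surface meeting each horizontal plane in a star-shaped Jordan curve is a catenoid, and he conjectured that the curves need not be assumed star-shaped. After work of Meeks-Rosenberg~\cite{mr}, this was proved by Collin~\cite{co}. In this paper we settle the same question for arbitrary parametric elliptic integrands, for which, to our knowledge, it was open.

In what follows, $F\colon\R^3\setminus\{0\}\to(0,\infty)$ is an \emph{elliptic integrand}: it is smooth, positively homogeneous of degree one, and $D^2F(\nu)$ is positive definite on $\nu^\perp$ for each $\nu\in S^2$. We do not require $F(-\nu)=F(\nu)$. A smooth oriented surface $M\subset\R^3$ with unit normal $\nu$ is \emph{$F$-minimal} if it is stationary for $\int_MF(\nu)\,d\H^2$, that is, if
\[
\tr\big(D^2F(\nu)\,d\nu\big)=0.
\]
In that case $\mu M+y$, with the same normal at corresponding points, is $F$-minimal for all $\mu\in\R\setminus\{0\}$ and $y\in\R^3$. We write $A$ for the second fundamental form and $K$ for the Gauss curvature. An \emph{annular end} is a properly embedded $F$-minimal surface diffeomorphic to $S^1\times[0,\infty)$.

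Our first theorem says that every elliptic integrand has a catenoid, and that Nitsche's condition characterizes it.

\begin{theorem}\label{nitsche}
Given an elliptic integrand $F$, there exists a properly embedded $F$-minimal annulus $\C_F$ that meets each horizontal plane in a Jordan curve. Any embedded $F$-minimal surface without boundary that meets each horizontal plane in a Jordan curve is equal to $\mu\,\C_F+y$, for some $\mu\neq0$ and $y\in\R^3$.
\end{theorem}

\begin{remark}
Since $F$ is arbitrary, so is the choice of the vertical direction. Anisotropic catenoids were previously known under symmetry assumptions on $F$, see~\emph{\cite{kp}} and the discussion in~\emph{\cite{ya}}.
\end{remark}

Most of the work goes into the next theorem, which concerns a single end. For the area functional it is the generalized Nitsche conjecture of~\cite{mr}, proved in~\cite{co}.

\begin{theorem}\label{ends}
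Let $F$ be an elliptic integrand and let $E\subset\{x_3\ge0\}$ be an annular end. Then
\[
\int_E|A|^2\,d\H^2<\infty.
\]
Moreover, either $x_3$ is bounded on $E$, or a subend of $E$ is the graph, over the exterior of a disk, of a function $u$ with $u\to\infty$ and $Du\to0$ at infinity.
\end{theorem}

Embeddedness cannot be dropped, even for the area. The Weierstrass data $g=ze^{z^2}$, $dh=dz/z$ define a properly immersed minimal annulus with $x_3=\log|z|$ and infinite total curvature.

As a consequence, one compact planar section is already enough.

\begin{corollary}\label{oneplane}
Let $M$ be a properly embedded $F$-minimal surface of finite topology, without boundary, such that $M\cap\{x_3=0\}$ is compact. Then $M$ has finite total curvature. If $M$ is an annulus, then $M=\mu\,\C_F+y$ for some $\mu\ne0$ and $y\in\R^3$.
\end{corollary}

For the area, Collin's theorem gives finite total curvature whenever $M$ has finite topology and at least two ends, because stable surfaces can be used to place the ends in half-spaces. We do not prove that reduction for general $F$.

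Collin's theorem was reproved by Colding-Minicozzi~\cite{cm} using their one-sided curvature estimate; see also the preprint of Chen~\cite{ch}. The arguments in~\cite{cm,co} depend on curvature estimates for stable minimal surfaces. For elliptic integrands, such estimates are known under an area bound~\cite{wh} or under a pinching condition on $F$~\cite{dhw,li}. What was known for general integrands is the half-space theorem for surfaces without boundary~\cite{be,ya}.

Our proof makes no use of stability. When $x_3$ is proper on an end, the Gauss map omits the two poles. It follows that, below suitable heights, the total curvature is at most a power of the \emph{logarithm} of the diameter. The co-area formula then gives a large cylinder that cuts the end along a nearly horizontal curve. Since this curve is embedded and has a lowest point, it must close up after one turn.

\section{Some results on the area of annular ends}

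We start by fixing notation and collecting the facts about $F$-minimal surfaces that we need. We let
\[
x'=(x_1,x_2),\qquad r=|x'|,\qquad s=|\nu\times e_3|=|\nabla x_3|,
\]
where $\nabla$ is the gradient on the surface. We write $|U|$ for the area of $U$, and we also use $d\H^2$ for the area form. The positive constants $c,C$ may depend on $F$ and on the end under consideration.

Let $a$ be the restriction of $D^2F(\nu)$ to the tangent plane. Since $a$ is uniformly positive and $\tr(a\,d\nu)=0$, we have
\begin{equation}\label{qc}
|A|^2\le-CK,
\end{equation}
and for any smooth function $u$ on $\R^3$,
\begin{equation}\label{mp}
\tr(a\nabla^2u)=\tr\big(a\,D^2u|_{TM}\big).
\end{equation}
In particular, linear functions satisfy the maximum principle, and a compact $F$-minimal surface lies in the convex hull of its boundary.

We will use the following theorem of Hartman-Wintner~\cite{hw}. Let $u\not\equiv0$ solve a linear second order elliptic equation with smooth coefficients on a connected surface. Then each zero of $u$ has finite order $k$, and near it the zero set consists of $2k$ arcs issuing from it. If $k\ge2$, it is an isolated zero of $\nabla u$, of index $1-k$.

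Let $\xi=DF(\nu)$. Given a unit vector, or a unit vector field, $n$, consider the one-forms
\begin{equation}\label{forms}
\alpha=\det(\xi,x,dx),\qquad
\omega_n=\det\big(\xi-DF(n),\,\xi-DF(-n),\,dx\big),
\end{equation}
and let $\omega=\omega_{e_3}$. By Lemma~\ref{formlemma} in the appendix,
\begin{gather}
d\alpha=2F(\nu)\,d\H^2,\qquad|\alpha|\le C|x|,\label{alpha}\\
d\omega=0,\qquad|\omega|\le Cs,\qquad dx_3\wedge\omega\ge cs^2\,d\H^2.\label{omega}
\end{gather}

For the rest of this section, $E\subset\{x_3\ge0\}$ is an annular end, and
\[
E(t):=E\cap\{x_3\le t\}.
\]
A Jordan curve in the interior of $E$ is \emph{essential} if it does not bound a disk in $E$. It then bounds a compact annulus together with $\partial E$. For a divergent sequence of essential curves, these annuli exhaust $E$. The first lemma tells us where to look for such curves.

\begin{lemma}\label{first}
Let $\rho>\max_{\partial E}r$ be a regular value of $r|_E$. Suppose that a path in $E$ starts on $\partial E$ and first meets $\{r=\rho\}$ at $p$. Then the component $\Gamma$ of $E\cap\{r=\rho\}$ through $p$ does not bound a disk in $E$.
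\end{lemma}

\begin{proof}
If $\Gamma=\partial\Delta$, then $r\le\rho$ on $\Delta$ by the convex hull property. Hence $\Delta$ contains the side of $\Gamma$ on which $r<\rho$. The part of the path before $p$ arrives from that side and does not meet $\Gamma$, so it lies in $\Delta$. This is impossible, as $\Delta\cap\partial E=\emptyset$.
\end{proof}

Next we bound the tilt and the area of $E$ in a slab. For minimal surfaces, estimates of this kind are due to Collin-Kusner-Meeks-Rosenberg~\cite{ckmr}. The form $\omega_n$ plays here the role of the vector fields of Solomon-White~\cite{sw}. Embeddedness is used to control the odd part of $F$.

\begin{lemma}\label{slab}
Given $\tau>0$, there exists $C$ such that for all large $R$,
\[
\int_{E(\tau)}s^2\,d\H^2\le C
\quad\text{and}\quad
\int_{E(\tau)\cap\{3\le r\le R\}}\frac{d\H^2}{(r\log r)^2}\le C\log\log R.
\]
\end{lemma}

\begin{proof}
We first observe that, outside a large cylinder, the signs of $\nu_3$ alternate along each vertical line transverse to $E$. Indeed, let $Z$ be a compact $2$-chain with $\partial Z=\partial E$. Since $E-Z$ is a locally finite cycle, there is a locally constant integer-valued function on $\R^3\setminus(E\cup Z)$ that increases by one when we cross $E\setminus Z$ in the direction of $\nu$. A subend $E'$ disjoint from $Z$ is connected, so this function has a single value $k$ on the negative side of $E'$ and the value $k+1$ on its positive side. The signs therefore alternate on the lines that miss the bounded set $Z\cup(E\setminus E')$.

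Write $(F_{ij}(\pm e_3))_{i,j\le2}=B\pm B'$, so that $B$ is positive definite, and let
\[
\varrho=(x'\cdot B^{-1}x')^{1/2},\qquad\ell(\varrho)=\log\log\varrho.
\]
Note that $\varrho$ is comparable to $r$. Fix a large regular value $\varrho_0$ of $\varrho|_E$. Take $R$ so large that $\e:=\tau/\ell(R)\le1$, and on $\{\varrho\ge\varrho_0\}$ define
\[
\psi=3\tau-\e\ell(\varrho),\qquad f=\max\{\psi-x_3,0\},\qquad
n=\frac{(-D\psi,1)}{\sqrt{1+|D\psi|^2}},\qquad\sigma=|\nu\times n|.
\]
Then $0\le f\le3\tau$ on $E$, and $f$ has compact support in $E\cap\{\varrho\ge\varrho_0\}$. Since $\ell''+\ell'/\varrho=-(\ell')^2$,
\[
\tr(BD^2\psi)=\e(\ell')^2,\qquad|D\psi|\le C\e\ell',\qquad|D^2\psi|\le C\e\ell'/\varrho.
\]
On $\{f>0\}$ we have $-df=\sqrt{1+|D\psi|^2}\;n\cdot dx$. By Lemma~\ref{formlemma}, with $\kappa=F(e_3)+F(-e_3)$, the density of $-d(f\omega_n)$ there is at least
\[
c\sigma^2+\kappa f\e(\ell')^2+\kappa f\nu_3\tr(B'D^2\psi)-Cf(\sigma+|D\psi|)|D^2\psi|.
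\]
The last term is at most $\frac c2\sigma^2+C(1+\tau)f\e(\ell')^2/\varrho$ in absolute value. Thus it is absorbed by the first two, provided $\varrho_0$ was chosen large, independently of $R$.

We integrate the third term by projecting to $\{x_3=0\}$. Along a vertical line $f$ is non-increasing and the signs of $\nu_3$ alternate, so that $|\sum\operatorname{sign}(\nu_3)f|\le3\tau$. The area formula gives
\[
\left|\int_{E\cap\{\varrho\ge\varrho_0\}}f\nu_3\tr(B'D^2\psi)\,d\H^2\right|
\le C\tau\int_{\{\varrho\ge\varrho_0,\ \e\ell\le3\tau\}}\e\ell'(\varrho)\,d\varrho\le C\tau^2.
\]
The integral of $f\omega_n$ over $E\cap\{\varrho=\varrho_0\}$ is bounded independently of $R$, because $E$ is proper. Hence, by Stokes' theorem,
\[
\int_{E\cap\{\varrho\ge\varrho_0,\ f>0\}}\big(\sigma^2+\e f(\ell')^2\big)\,d\H^2\le C.
\]
On $U=E(\tau)\cap\{\varrho_0\le\varrho\le R\}$ we have $f\ge\tau$, and so $\int_U(\ell')^2\le C\ell(R)$. This gives the second estimate. Since $s\le\sigma+C\e\ell'$, we also get $\int_Us^2\le C+C\e^2\ell(R)\le C$, and the first estimate follows on letting $R\to\infty$.
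\end{proof}

We can now deal with the ends on which $x_3$ does not tend to infinity.

\begin{lemma}\label{bounded}
Suppose that $x_3$ is not proper on $E$. Then $x_3$ is bounded, $E$ has finite total curvature, and there is a divergent sequence of essential Jordan curves $\Gamma_j$ with $\int_{\Gamma_j}s\,d\H^1\to0$.
\end{lemma}

\begin{proof}
For some $\tau>1+\max_{\partial E}x_3$, the set $E\cap\{x_3<\tau-1\}$ is unbounded. By the maximum principle, each of its components that does not contain $\partial E$ is unbounded. After increasing $\tau$, we can thus assume that the component $V$ containing $\partial E$ is unbounded.

By Lemma~\ref{slab} and the Cauchy-Schwarz inequality,
\[
\int_{E(\tau)\cap\{3\le r\le R\}}s\,|\nabla\log\log r|\,d\H^2\le C(\log\log R)^{1/2}.
\]
The co-area formula then gives regular values $\rho_j\to\infty$ of $r$ such that
\[
\int_{E(\tau)\cap\{r=\rho_j\}}s\,d\H^1\to0.
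\]
Let $\Gamma_j\subset\{r=\rho_j\}$ be the curve obtained by applying Lemma~\ref{first} to a path in $V$. It has a point below height $\tau-1$, so for large $j$ it cannot reach height $\tau$. It is therefore compact, and hence an essential Jordan curve. The maximum principle on the annuli bounded by $\partial E$ and $\Gamma_j$ shows that $x_3\le\tau$ on $E$.

We claim that $E$ has quadratic area growth. Fix $r_0>\max_{\partial E}r$ and let
\[
\phi(r)=\max\big\{\max(r,r_0)^{-2}-R^{-2},\,0\big\},
\]
so that $2\phi+r\phi'=-2R^{-2}$ for $r_0<r<R$. By Lemma~\ref{formlemma}, the density of $dr\wedge\alpha$ differs from $rF(\nu)$ by at most $C|x\cdot\nu|\le C(rs+\tau)$. Stokes' theorem for $\phi\alpha$ gives
\[
\frac2{R^2}\int_{E\cap\{r_0<r<R\}}F(\nu)\,d\H^2
\le C+C\int_{E\cap\{r>r_0\}}\big(s^2+r^{-3}\big)\,d\H^2.
\]
The right hand side is finite by Lemma~\ref{slab}, which implies in particular that $|E\cap\{r\le\rho\}|\le C\rho^{5/2}$ for large $\rho$. This proves the claim.

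Attach a disk to $E$ along $\partial E$ and extend the metric. We get a complete plane with quadratic area growth and with $K\le0$ outside a compact set. On a complete plane with $\int K^+<\infty$, the areas of the geodesic balls $\mathcal B_R$ satisfy
\[
\lim_{R\to\infty}\frac{2|\mathcal B_R|}{R^2}=2\pi-\int K\,d\H^2,
\]
whether or not the right hand side is finite, see~\cite[Chapter 5]{sst}. Hence $\int_E|K|<\infty$, and \eqref{qc} completes the proof.
\end{proof}

\section{Proper height implies graphical}\label{propersec}

This section is devoted to the proof of Theorem~\ref{ends}. In view of Lemma~\ref{bounded}, we consider an annular end $E$ on which $x_3\to\infty$.

Let $t>\max_{\partial E}x_3$ be a regular value of $x_3$. By the maximum principle, no component of $\{x_3=t\}$ bounds a disk and no two components bound an annulus. Thus $\{x_3=t\}$ is one essential Jordan curve. Since critical points of $x_3$ are isolated and have negative index, the Poincar\'e-Hopf theorem shows that there are none in the annulus between two such curves. After passing to a subend and translating, we can therefore assume that
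\[
\partial E=E\cap\{x_3=0\}\quad\text{and}\quad s>0\text{ on }E.
\]
Each $E(t)$, $t>0$, is now a compact annulus. Since $\omega$ is closed, \eqref{omega} and Stokes' theorem for $x_3\omega$ give
\begin{equation}\label{flux}
\int_{E\cap\{t_1<x_3<t_2\}}s^2\,d\H^2\le C(t_2-t_1)\left|\int_{\partial E}\omega\right|,
\qquad0\le t_1<t_2.
\end{equation}

Because the Gauss map omits $\pm e_3$, we can write it in Mercator coordinates,
\[
\nu=(s\cos\theta,\,s\sin\theta,\,\tanh\lambda),\qquad s=1/\cosh\lambda.
\]
The vector $(\cos\theta,\sin\theta)$ is normal to the embedded plane curve $\partial E$. Hence the closed form $d\theta$ has period $\pm2\pi$ on every essential Jordan curve. Moreover,
\[
|A|^2=s^2\big(|\nabla\lambda|^2+|\nabla\theta|^2\big)\quad\text{and}\quad
-K\,d\H^2=s^2\,d\lambda\wedge d\theta,
\]
so that \eqref{qc} becomes
\begin{equation}\label{jac}
\frac{|A|^2}{s^2}\,d\H^2=\big(|\nabla\lambda|^2+|\nabla\theta|^2\big)\,d\H^2\le C\,d\lambda\wedge d\theta.
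\end{equation}

A first consequence is a maximum principle for $\lambda$. As in~\cite{ss} and~\cite[Lemma 3.1]{bt}, the point is that the Jacobian of the Gauss map integrates to zero over a suitable sublevel set.

\begin{lemma}\label{lambda}
Let $U$ be a compact connected $F$-minimal surface on which $s>0$. If $\lambda>L$ on $\partial U$, then $\lambda\ge L$ on $U$. The same holds for $-\lambda$.
\end{lemma}

\begin{proof}
Let $w=\min\{\lambda-L,0\}$. By \eqref{jac}, $\int_U|\nabla w|^2\le C\int_Ud(w\,d\theta)=0$, and so $w\equiv0$. For $-\lambda$, replace $\theta$ by $-\theta$.
\end{proof}

We next prove the logarithmic bound for the total curvature. It is the counterpart of the classical bound for the characteristic of a holomorphic function in terms of its maximum modulus, and the heights are selected by Borel's growth argument, cf.~\cite{ha}. Let
\[
N(t):=\log\,\max_{E(t)}r.
\]

\begin{lemma}\label{logbound}
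We have $t\le Ce^{N(t)}$ for all $t>0$. Furthermore, there are arbitrarily large $t$ such that, with $N=N(t)$ and $\d=tN^{-1/4}$,
\[
\int_{E(t+\d)}\frac{|A|^2}{s^2}\,d\H^2\le CN^3.
\]
\end{lemma}

\begin{proof}
Let $u=r^2-c_0(x_3-t/2)^2$, and let $a_1\le a_2$ be the eigenvalues of $a$. By \eqref{mp},
\[
\tr(a\nabla^2u)=2\tr a-2(1+c_0)\,a(\nabla x_3,\nabla x_3)\ge2(a_1-c_0a_2),
\]
which is positive if $c_0=c_0(F)>0$ is small. Thus the maximum of $u$ over $E(t)$ is attained on the boundary. Since $u\ge0$ at height $t/2$, we get $c_0t^2/4\le e^{2N(t)}$. This is the first assertion, and it shows that $N(t)\to\infty$.

There are arbitrarily large $t$ for which
\begin{equation}\label{borel}
N\big(t+3tN(t)^{-1/4}\big)\le2N(t).
\end{equation}
Otherwise, starting from a large $t_0$, the sequence $t_{k+1}=t_k(1+3N(t_k)^{-1/4})$ would satisfy $N(t_k)\ge2^kN(t_0)$. The product $\prod_k(1+3N(t_k)^{-1/4})$ would converge, so $t_k$ would stay bounded while $N(t_k)\to\infty$. This contradicts the compactness of the sets $E(t)$.

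Fix a large $t$ satisfying \eqref{borel}. Then $N^{-1/4}\le\d\le t$ and $|x|\le Ce^{2N}$ on $E(t+3\d)$. For $i=1,2$, let $\phi_i$ be the continuous function of $x_3$ that equals $1$ below height $t+i\d$, vanishes above height $t+(i+1)\d$, and is linear in between. In that range $|\nabla\phi_i|=s/\d$.

Apply Stokes' theorem to $\phi_2^2\alpha$. Using \eqref{alpha}, the Cauchy-Schwarz inequality and \eqref{flux}, we obtain
\begin{equation}\label{area}
|E(t+2\d)|\le C+C\int_E|x|^2|\nabla\phi_2|^2\,d\H^2\le C+\frac{Ce^{4N}}{\d}\le Ce^{5N}.
\end{equation}
Similarly,
\[
\int_E\phi_1^2\,d\lambda\wedge d\theta=\int_{\partial E}\lambda\,d\theta-2\int_E\phi_1\lambda\,d\phi_1\wedge d\theta,
\]
and so \eqref{jac} and the Cauchy-Schwarz inequality give
\[
\int_{E(t+\d)}\frac{|A|^2}{s^2}\,d\H^2\le C+\frac C{\d^2}\int_{E\cap\{t+\d<x_3<t+2\d\}}\lambda^2s^2\,d\H^2.
\]
Now $\lambda^2s^2=\lambda^2/\cosh^2\lambda\le Ce^{-|\lambda|}$. Treating separately the points where $|\lambda|\le5N$ and those where $|\lambda|>5N$, we find that
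\[
\lambda^2s^2\le25N^2s^2+Ce^{-5N}.
\]
By \eqref{flux} and \eqref{area}, we conclude that
\[
\int_{E(t+\d)}\frac{|A|^2}{s^2}\,d\H^2\le C+\frac{C(N^2\d+1)}{\d^2}\le CN^3.\qedhere
\]
\end{proof}

With this bound we can cut $E$ along closed graphs over large circles.

\begin{lemma}\label{circles}
There are regular values $\rho_j\to\infty$ of $r$ and essential Jordan curves $\Gamma_j\subset E\cap\{r=\rho_j\}$ such that each $\Gamma_j$ is a graph over the circle of radius $\rho_j$,
\[
\sup_{\Gamma_j}s\to0\quad\text{and}\quad\int_{\Gamma_j}|\vec k|\,d\H^1\le C,
\]
where $\vec k$ is the curvature vector of $\Gamma_j$ in $\R^3$.
\end{lemma}

\begin{proof}
Let $t$, $N$ and $\d$ be as in Lemma~\ref{logbound}, with $t$ large, and let
\[
S_\rho=E(t+\d)\cap\{r=\rho\},\qquad G=\frac{s^2}{t}+\frac{|A|^2}{s^2N^3}.
\]
By the co-area formula, \eqref{flux} and Lemma~\ref{logbound},
\[
\int_{e^{3N/4}}^{e^N}\left(\rho\int_{S_\rho}G\,d\H^1\right)\frac{d\rho}\rho\le\int_{E(t+\d)}G\,d\H^2\le C.
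\]
The interval of integration has measure $N/4$ with respect to $d\rho/\rho$. By Sard's theorem, we can pick a regular value $\rho\in(e^{3N/4},e^N)$ of $r|_E$ such that
\begin{equation}\label{slice}
\int_{S_\rho}s^2\,d\H^1\le\frac{Ct}{\rho N}
\quad\text{and}\quad
\int_{S_\rho}\frac{|A|^2}{s^2}\,d\H^1\le\frac{CN^2}\rho.
\end{equation}
Since $t\le Ce^N$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eta}
\int_{S_\rho}|A|\,d\H^1\le\frac{C\sqrt{tN}}\rho\le C\sqrt N\,e^{-N/4}=:\eta,
\end{equation}
and $\eta\to0$ as $t\to\infty$.

Join $\partial E$ to a point where $r=e^N$ by a path in $E(t)$, and let $p$ and $\Gamma$ be as in Lemma~\ref{first}. Let $\gamma\subset\Gamma$ be the component of $S_\rho$ through $p$. Then $x_3(p)\le t$. Either $\gamma=\Gamma$ is an essential Jordan curve, or $\gamma$ is a compact arc with both endpoints at height $t+\d$.

\begin{claim}\label{flat}
If $t$ is large, then $s\le\frac12$ on $\gamma$.
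\end{claim}

\begin{proof}[Proof of Claim~\ref{flat}]
By \eqref{eta}, the oscillation of $\nu$ on $\gamma$ is at most $\eta<\frac14$. If the claim fails, we thus have $s\ge\frac14$ on all of $\gamma$. If $\gamma$ is an essential Jordan curve, this gives
\[
2\pi\le\int_\gamma|\nabla\theta|\,d\H^1\le\int_\gamma\frac{|A|}s\,d\H^1\le4\eta.
\]
If $\gamma$ is an arc, it gives
\[
tN^{-1/4}=\d\le\int_\gamma s\,d\H^1\le4\int_\gamma s^2\,d\H^1\le\frac{Ct}{\rho N}.
\]
Both inequalities are false for large $t$.
\end{proof}

By the claim, the unit tangent of $\gamma$ has vertical component at most $\frac12$. We can therefore parametrize $\gamma$ by the polar angle,
\[
\varphi\mapsto\big(\rho\cos\varphi,\,\rho\sin\varphi,\,z(\varphi)\big),
\]
with speed at most $2\rho$. Here $\varphi$ ranges over a compact interval if $\gamma$ is an arc, and over $\R$ if $\gamma$ is closed. Let $\varphi_0$ be a point where $z$ attains its minimum, so that $z(\varphi_0)\le t$. As long as $|\varphi-\varphi_0|\le2\pi$, \eqref{slice} gives
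\[
z(\varphi)-z(\varphi_0)\le(4\pi\rho)^{1/2}\left(\int_\gamma s^2\,d\H^1\right)^{1/2}\le C\sqrt{t/N}<\d.
\]
Hence the height $t+\d$ is not reached, and $z$ is defined on all of $[\varphi_0-2\pi,\varphi_0+2\pi]$. The function $z(\varphi+2\pi)-z(\varphi)$ is non-positive at $\varphi_0-2\pi$ and non-negative at $\varphi_0$, so it has a zero. Since $E$ is embedded, $\gamma$ closes up after one turn. It is thus an essential Jordan curve and a graph over the circle of radius $\rho$.

The length of $\gamma$ lies between $2\pi\rho$ and $4\pi\rho$. By \eqref{slice}, $\min_\gamma s^2\le Ct/\rho^2\le Ce^{-N/2}$, and so $\sup_\gamma s\le C\eta$ by \eqref{eta}. Finally, $\vec k$ lies in the plane spanned by $\nu$ and $Dr$, and
\[
|\nu\cdot Dr|\le\tfrac12,\qquad|\vec k\cdot\nu|\le|A|,\qquad|\vec k\cdot Dr|\le1/\rho.
\]
Therefore $|\vec k|\le C(|A|+1/\rho)$, whose integral over $\gamma$ is bounded. The lemma follows by letting $t\to\infty$ through the values given by Lemma~\ref{logbound}.
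\end{proof}

We now have all that is needed for Theorem~\ref{ends}, which we state again.

\begin{thmB}
Let $F$ be an elliptic integrand and let $E\subset\{x_3\ge0\}$ be an annular end. Then $\int_E|A|^2\,d\H^2<\infty$. Moreover, either $x_3$ is bounded on $E$, or a subend of $E$ is the graph, over the exterior of a disk, of a function $u$ with $u\to\infty$ and $Du\to0$ at infinity.
\end{thmB}

\begin{proof}
If $x_3$ is not proper, this is Lemma~\ref{bounded}. Otherwise, let $\Gamma_j$ be as in Lemma~\ref{circles} and let $\Omega_j$ be the annulus bounded by $\partial E$ and $\Gamma_j$. By the Gauss-Bonnet theorem,
\[
\int_{\Omega_j}(-K)\,d\H^2\le\int_{\partial E}|\vec k|\,d\H^1+\int_{\Gamma_j}|\vec k|\,d\H^1\le C.
\]
The annuli $\Omega_j$ exhaust $E$, so the total curvature is finite by \eqref{qc}.

After passing to a subsequence, the $\Omega_j$ increase, and $\lambda$ tends uniformly on $\Gamma_j$ either to $+\infty$ or to $-\infty$. Lemma~\ref{lambda}, applied between consecutive curves, shows that $\lambda$ has the same limit along $E$. That is, $\nu$ converges to $e_3$ or to $-e_3$.

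Take $j$ large and $k>j$. On the annulus between $\Gamma_j$ and $\Gamma_k$, the vertical projection is a local diffeomorphism. Since $r\le\rho_j$ on $\Omega_j$, this annulus leaves $\Gamma_j$ on the side $r>\rho_j$, and similarly it reaches $\Gamma_k$ from the side $r<\rho_k$. Both curves are graphs over their circles. Hence the points between the two circles have one preimage and the points outside the closed ring have none. Letting $k\to\infty$, we obtain the required graph.
\end{proof}

\section{Characterization of the catenoid in terms of its horizontal sections}

Here we construct $\C_F$ and deduce Theorem~\ref{nitsche} and Corollary~\ref{oneplane} from the results above. We work with support functions, for which the equation is linear.

Given a function $h$ on an open subset of $S^2$, let $X_h(\nu)=\nabla h+h\nu$, where derivatives are now taken on $S^2$. Then $dX_h=\nabla^2h+hI$. Where this matrix is invertible, $X_h$ is an immersion with normal $\nu$ at $X_h(\nu)$. Conversely, a surface whose Gauss map is a diffeomorphism onto its image is parametrized by $X_h$, with $h=x\cdot\nu$. Since $d\nu=(\nabla^2h+hI)^{-1}$, such a surface is $F$-minimal if and only if
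\[
\mathcal Lh:=\tr\big(\cof(a)(\nabla^2h+hI)\big)=0,\qquad a=\nabla^2F+FI,
\]
where $\cof(a)$ is the cofactor matrix. This matrix is divergence free, so $\mathcal L$ is a self-adjoint elliptic operator, and $-\mathcal L$ has quadratic form
\[
Q(u)=\int_{S^2}\big(\cof(a)(\nabla u,\nabla u)-(\tr a)\,u^2\big)\,d\H^2.
\]
By a theorem of Hilbert, see~\cite[\S52]{bf}, $\mathcal L$ has exactly one positive eigenvalue, this eigenvalue is simple, and the kernel of $\mathcal L$ consists of the linear functions $y\cdot\nu$.

\begin{definition}
The measure $\d_{e_3}+\d_{-e_3}$ annihilates the linear functions, so there is a distribution $h_0$ with
\[
\mathcal Lh_0=\d_{e_3}+\d_{-e_3}.
\]
We let $\C_F:=X_{h_0}(S^2\setminus\{\pm e_3\})$, which is well defined up to a translation.
\end{definition}

The function $h_0$ is smooth away from the poles. At the poles it has the logarithmic singularity of a fundamental solution, so that $h_0\to-\infty$ and $|\nabla h_0|\le C/s$. We show that $\C_F$ is embedded by counting nodal domains, in the manner of Courant and Cheng~\cite{cg}.

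\begin{lemma}\label{exist}
$\C_F$ is a properly embedded $F$-minimal annulus that meets each horizontal plane in a Jordan curve.
\end{lemma}

\begin{proof}
Given $y\in\R^3$, let $u=h_0-y\cdot\nu$. Then $X_{h_0}(\nu)=y$ exactly when $u$ has a zero of order at least two at $\nu$. If $dX_{h_0}$ is singular at such a point, then it vanishes there, because $\mathcal Lh_0=0$, and the zero has order at least three. Thus, if $X_{h_0}$ is not an injective immersion, then for some $y$ the orders $k_i$ of the multiple zeros of $u$ satisfy $\sum(k_i-1)\ge2$.

The zero set of $u$ stays away from the poles. By the Hartman-Wintner theorem, it is a finite graph whose vertices have degrees $2k_i$. By Euler's formula, its complement in $S^2$ has at least $2+\sum(k_i-1)\ge4$ components. Two of them, $U_1$ and $U_2$, contain no pole. Let $u_i$ be equal to $u$ on $U_i$ and to zero elsewhere. Then $Q$ vanishes on the span of $u_1$ and $u_2$. Some non-zero element of this span is orthogonal to the first eigenfunction. By Hilbert's theorem, it must be a linear function. But it vanishes near the poles, which is a contradiction.

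Hence $X_{h_0}$ is an injective $F$-minimal immersion. Its third coordinate is
\[
h_0\nu_3+\nabla h_0\cdot e_3=h_0\nu_3+O(1),
\]
which tends to $\mp\infty$ at $\pm e_3$. So $x_3$ is proper on $\C_F$. It has no critical points since $\nu\ne\pm e_3$, and therefore each of its level sets is a Jordan curve.
\end{proof}

The converse holds for any embedded annulus with proper height function.

\begin{theorem}\label{unique}
Let $M$ be an embedded $F$-minimal surface diffeomorphic to $S^1\times\R$ on which $x_3$ is proper. Then $M=\mu\,\C_F+y$ for some $\mu\ne0$ and $y\in\R^3$.
\end{theorem}

\begin{proof}
By the maximum principle, $x_3\to+\infty$ along one end and $x_3\to-\infty$ along the other. As at the beginning of Section~\ref{propersec}, $x_3$ has no critical points, so $\lambda$ and $d\theta$ are defined on $M$, and $d\theta$ has period $\pm2\pi$. Theorem~\ref{ends}, applied to the upper ends of $M$ and $-M$, shows that $\lambda$ tends to $+\infty$ or to $-\infty$ along each end. By Lemma~\ref{lambda}, the two limits are different. Hence $\nu\colon M\to S^2\setminus\{\pm e_3\}$ is a proper map of degree $\pm1$.

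Given $p\in M$, the function $(x-p)\cdot\nu(p)$ vanishes at $p$ to a finite order $k\ge2$. By the Hartman-Wintner theorem, $p$ is isolated in its fiber under $\nu$, and the local degree of $\nu$ at $p$ is $1-k\le-1$. Consequently, each fiber consists of one point, at which $k=2$. There $A\ne0$, and so $K<0$ by \eqref{qc}. Thus $\nu$ is a diffeomorphism, and $M$ is parametrized by $X_h$, where $\mathcal Lh=0$ on $S^2\setminus\{\pm e_3\}$.

Replacing $M$ by $-M$ if necessary, we can assume that $x_3\to\pm\infty$ as $\nu\to\pm e_3$. If $\beta$ denotes the spherical distance from $e_3$, then
\[
x_3=h\cos\beta-\frac{\partial h}{\partial\beta}\sin\beta
=-\sin^2\beta\,\frac\partial{\partial\beta}\left(\frac h{\sin\beta}\right).
\]
So $h/\sin\beta$ increases along the meridians as we approach either pole, and $h$ is bounded below.

Near a pole, $w=h/|\nu_3|$ is then bounded below and solves $\dv(\nu_3^2\cof(a)\nabla w)=0$ in a punctured disk. By B\^ocher's theorem for uniformly elliptic equations in divergence form~\cite{se}, such a solution has at most a logarithmic singularity, and it solves the equation across the puncture with a multiple of the Dirac mass on the right hand side. Therefore
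\[
\mathcal Lh=\mu\,\d_{e_3}+\mu'\d_{-e_3}
\]
for some constants $\mu,\mu'$. Testing with $\nu_3$, which is in the kernel of $\mathcal L$, gives $\mu=\mu'$. Hence $h=\mu h_0+y\cdot\nu$ for some $y$, that is, $X_h=\mu X_{h_0}+y$. Since $X_h$ is not constant, $\mu\neq0$.
\end{proof}

It remains to deduce the two other results in the introduction.

\begin{thmA}
Given an elliptic integrand $F$, there exists a properly embedded $F$-minimal annulus $\C_F$ that meets each horizontal plane in a Jordan curve. Any embedded $F$-minimal surface without boundary that meets each horizontal plane in a Jordan curve is equal to $\mu\,\C_F+y$, for some $\mu\neq0$ and $y\in\R^3$.
\end{thmA}

\begin{proof}
Existence is Lemma~\ref{exist}. Let $M$ be as in the second statement. At a critical point of $x_3$, the level set would contain at least four arcs issuing from that point, so there are no critical points. The gradient flow of $x_3$ thus gives a product neighborhood of each level curve, foliated by horizontal Jordan curves. These are entire level sets, by hypothesis. It follows that $x_3\colon M\to\R$ is a circle bundle, and Theorem~\ref{unique} applies.
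\end{proof}

\begin{corC}
Let $M$ be a properly embedded $F$-minimal surface of finite topology, without boundary, such that $M\cap\{x_3=0\}$ is compact. Then $M$ has finite total curvature. If $M$ is an annulus, then $M=\mu\,\C_F+y$ for some $\mu\ne0$ and $y\in\R^3$.
\end{corC}

\begin{proof}
Outside a compact set, $M$ consists of finitely many annular ends $E$ disjoint from $\{x_3=0\}$. Theorem~\ref{ends} applies to $E$ or to $-E$, so $M$ has finite total curvature.

Suppose that $M$ is an annulus. By Lemma~\ref{bounded}, on each end $x_3$ is either bounded or proper. In the first case the period of $\omega$ around the end vanishes, by Lemma~\ref{bounded} and the bound $|\omega|\le Cs$. In the second case it does not vanish, by \eqref{flux}. Since $\omega$ is closed, the two ends are of the same kind.

If $x_3$ is bounded on both, we apply Stokes' theorem to $x_3\omega$ between the curves given by Lemma~\ref{bounded} in the two ends. In the limit, \eqref{omega} gives $\int_Ms^2=0$. Then $M$ is a plane, which is not an annulus. Hence $x_3$ is proper on $M$, and we conclude by Theorem~\ref{unique}.
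\end{proof}

\section{Appendix}

We verify here the properties of the forms \eqref{forms}. Recall that $\kappa=F(e_3)+F(-e_3)$ and $(F_{ij}(\pm e_3))_{i,j\le2}=B\pm B'$.

\begin{lemma}\label{formlemma}
On an $F$-minimal surface the following hold, where $\sigma=|\nu\times n|$ and the constants depend only on $F$.
\begin{itemize}
\item[(i)] $d\alpha=2F(\nu)\,d\H^2$ and $dr\wedge\alpha=\big(rF(\nu)-(x\cdot\nu)(\xi\cdot Dr)\big)\,d\H^2$.
\item[(ii)] $|\omega_n|\le C\sigma$ and $(n\cdot dx)\wedge\omega_n\ge c\sigma^2\,d\H^2$.
\item[(iii)] If $n$ is constant, then $d\omega_n=0$. If $n=(-D\psi,1)/\sqrt{1+|D\psi|^2}$ for a function $\psi(x')$ with $|D\psi|\le1$, then $d\omega_n=J\,d\H^2$, where
\[
\big|J+\kappa\tr\big((B+\nu_3B')D^2\psi\big)\big|\le C(\sigma+|D\psi|)\,|D^2\psi|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\tau_1,\tau_2$ be a positive orthonormal basis of the tangent plane. For vectors $p,q,w$ we have
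\begin{equation}\label{wedge}
(p\cdot dx)\wedge\det(q,w,dx)=\big((p\cdot w)(q\cdot\nu)-(p\cdot q)(w\cdot\nu)\big)\,d\H^2.
\end{equation}
For a linear map $P$ with values in $\R^3$, let
\[
[P,w]=\det(P\tau_1,w,\tau_2)-\det(P\tau_2,w,\tau_1).
\]
If $P$ maps the tangent plane to itself, then $[P,w]=-(w\cdot\nu)\tr(P|_{\nu^\perp})$. The map $d\xi=a\,d\nu$ is of this kind and has trace zero. Thus $[d\xi,w]=0$ for every $w$.

Since $\xi\cdot\nu=F(\nu)$, we get $d\alpha(\tau_1,\tau_2)=[d\xi,x]+2\,\xi\cdot\nu=2F(\nu)$. The second formula in (i) is a case of \eqref{wedge}.

For (ii), let $\xi^\pm=DF(\pm n)$ and $v=\xi^+-\xi^-$, so that $n\cdot v=F(n)+F(-n)\ge c$. We have
\[
|\omega_n|\le|\xi-\xi^+|\,|\xi-\xi^-|\le C|\nu-n|\,|\nu+n|=2C\sigma.
\]
By convexity of $F$, $n\cdot\xi^-\le n\cdot\xi\le n\cdot\xi^+$. Hence there is a point $\zeta$ on the segment from $\xi^-$ to $\xi^+$ with $n\cdot\zeta=n\cdot\xi$. Since $\omega_n=\det(\xi-\zeta,v,dx)$, \eqref{wedge} gives
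\[
(n\cdot dx)\wedge\omega_n=(n\cdot v)\big((\xi-\zeta)\cdot\nu\big)\,d\H^2.
\]
By ellipticity,
\[
(\xi-\xi^\pm)\cdot\nu=F(\nu)-DF(\pm n)\cdot\nu\ge c|\nu\mp n|^2\ge c\sigma^2,
\]
and (ii) follows by taking a convex combination.

For (iii), differentiating $\omega_n$ gives
\[
J=[d\xi,v]-[D\xi^+,\xi-\xi^-]+[D\xi^-,\xi-\xi^+].
\]
The first term vanishes, and so do the others if $n$ is constant. In the second case, let $m=(-D\psi,1)$, so that $\xi^\pm=DF(\pm m)$. At a fixed point of space, the sum of the last two terms is a function of $\nu\in S^2$ with Lipschitz constant at most $C|D^2\psi|$. The maps $D\xi^\pm$ take values in $n^\perp$, so at $\nu=\pm n$ this function equals
\[
\pm(n\cdot v)\dv\xi^\pm=-(n\cdot v)\sum_{i,j\le2}F_{ij}(\pm m)\,\psi_{ij}.
\]
This differs from $-\kappa\tr((B\pm B')D^2\psi)$ by at most $C|D\psi||D^2\psi|$. Finally, for one choice of the sign we have $|\nu\mp n|\le\sqrt2\,\sigma$, and then $|\nu_3\mp1|\le C(\sigma+|D\psi|)$. This proves (iii).
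\end{proof}

\end{document}
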